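\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\SU}{\operatorname{SU}}
\newcommand{\Nrd}{\operatorname{Nrd}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\sgn}{\operatorname{sgn}}

\newtheorem{df}{Definition}[section]
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{lem}[df]{Lemma}
\newtheorem{rem}[df]{Remark}
\newtheorem{fact}[df]{Fact}
\numberwithin{equation}{section}

\title[Isospectral hyperbolic $3$-manifolds]{Linked orientations and isospectral hyperbolic $3$-manifolds with different Betti numbers}
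\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we construct closed hyperbolic $3$-manifolds that have the same Laplace spectrum on functions but different first Betti numbers and different length multiplicities. Moreover, we construct closed hyperbolic $3$-manifolds that are isospectral on $p$-forms for all $p$ but are not strongly isospectral. This answers two questions listed by Lauret and Linowitz.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{intro}

Since Vign\'eras \cite{Vig80} found closed hyperbolic manifolds that are isospectral but not isometric, many such pairs have been constructed, mostly by the method of Sunada \cite{Sun85}. These pairs share much more than the spectrum on functions. Two closed Riemannian manifolds are called \emph{$p$-isospectral} if their Hodge Laplacians on $p$-forms have the same spectrum with multiplicities, and \emph{isospectral} if this holds for $p=0$. They are called \emph{strongly isospectral} if it holds for every natural self-adjoint elliptic operator on a natural vector bundle. The pairs of Vign\'eras and Sunada are strongly isospectral.

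In non-negative curvature these notions differ. Ikeda's lens spaces \cite{Ike80} are isospectral but not strongly isospectral. There are isospectral flat manifolds with different Betti numbers \cite{MiR01}, and lens spaces that are $p$-isospectral for all $p$ but not strongly isospectral \cite{LMR16}. On the other hand, the notions coincide for closed hyperbolic surfaces, and even for $2$-orbifolds \cite{DR11}. In higher dimensions, the survey of Lauret and Linowitz \cite[\S8]{LL24} lists the following problems as open.
\begin{itemize}
\item[(Q1)] Can two hyperbolic manifolds be isospectral without being strongly isospectral?
\item[(Q2)] Can they be $p$-isospectral for all $p$ without being strongly isospectral?
\end{itemize}

The closest work is that of Bartel and Page \cite{BP24}. They found closed hyperbolic $3$-\emph{orbifolds} that are isospectral but not $1$-isospectral, and others that are $p$-isospectral for all $p$ but not representation equivalent. The idea that the difference of two spectra can be confined to Hecke characters of a quadratic extension, and that these characters may miss the forms of a given degree, is theirs. To our knowledge, no example without singular points was known.

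Now, we state the main results. They answer both questions in the smallest possible dimension.

\begin{thm}\label{mainA}
For every integer $s\geq0$, there exist closed orientable arithmetic hyperbolic $3$-manifolds $M_+$ and $M_-$ such that
\begin{enumerate}
\item $M_+$ and $M_-$ are isospectral,
\item $|b_1(M_+)-b_1(M_-)|=2^{s+1}$,
\item for some $\ell$, they have different numbers of closed geodesics of length $\ell$.
\end{enumerate}
For each $s$, such pairs exist in infinitely many commensurability classes.
\end{thm}

\begin{thm}\label{mainB}
There exist infinitely many pairs of closed orientable arithmetic hyperbolic $3$-manifolds that are $p$-isospectral for all $p$, but whose connection Laplacians on trace-free symmetric $2$-tensors have different spectra.
\end{thm}

The examples are explicit. The simplest pair consists of two cyclic triple covers of the orbifold attached to a maximal order in a quaternion algebra over $\Q(\sqrt{-15})$, ramified at one prime above $2$ and one prime above $17$. We remark that isospectral hyperbolic $3$-manifolds are sometimes said to have the same complex length spectrum (see the introduction of \cite{PR07}), and that equality of complex lengths is an additional hypothesis in the recent rigidity theorems of Katz and McReynolds \cite{KM26}. By Theorem \ref{mainA}, it does not follow from the spectrum on functions. We do not treat dimensions larger than $3$.

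We explain the method. Let $D$ be a quaternion algebra over a number field $k$. By Labesse and Langlands \cite{LaL79}, two adelically conjugate congruence subgroups of $\SL_1(D)$ have spectra that differ only by forms attached to quadratic extensions $E/k$. A root of unity in $E$ can keep these forms out of the spectrum on functions. However, roots of unity in $E\subset D$ also produce torsion. The problem is to remove the torsion without losing their effect.

The local sign that we use appears in Kakuhama's study of quaternionic dual pairs \cite{Kak24}. There, the label of a representation in its $L$-packet depends on a presentation of the group as a rigid inner twist \cite{Kal16}. Conjugating the presentation by a rational point of the adjoint group multiplies the label by a character \cite[\S5.5]{Kak24}. For $\SL_1(D)$ over a $p$-adic field, this can exchange the two members of a packet (cf.\ \cite[\S9]{Kak24}). No presentation is preferred, so Kakuhama \emph{links} the presentations of the two members of a dual pair, in such a way that these changes occur on both sides and cancel \cite[\S6]{Kak24}.

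We work with the groups $\SL_1(D_w)$ at the ramified places $w$ of a single global algebra. The construction has two steps. The first step is to encode the sign at $w$ as an \emph{orientation}. Families of orientations fall into two classes under a relation that we call linking, by analogy. The second step is to impose a congruence condition that ties the places $w$ together. The spectrum of the resulting lattice depends only on the link class, and the two classes give $M_+$ and $M_-$. Because the condition involves several places, it can exclude a root of unity from the lattice while still prescribing the values of the relevant characters on it. The proofs use no result of \cite{Kak24}. They rest on the Selberg trace formula, stabilized as in \cite{LaL79}, and we carry out the computation in full.

Finally, we describe the organization of the paper. In \S\ref{settings}, we fix the notation and recall the trace formula. In \S\ref{links}, we define the orientations, the link, and the lattices. In \S\ref{comparison}, we compute the difference of the two spectra (Theorem \ref{formula}). We prove Theorem \ref{mainA} in \S\ref{caseA} and Theorem \ref{mainB} in \S\ref{caseB}. The elementary facts on the two number fields that we use are verified in the appendix (\S\ref{app}).

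\section{Settings}\label{settings}

\subsection{Notations}\label{notations}

Throughout, $k$ is a number field with exactly one complex place $v_0$. We denote its real places by $v_1,\ldots,v_r$ and its ring of adeles by $\A$. For a finite place $v$, we denote by $q_v$ the order of the residue field and by $\varpi_v$ a uniformizer. We assume the following condition, which we will verify in our examples.
\begin{itemize}
\item[(H)] There is exactly one quadratic extension $E/k$ that is unramified at all finite places. Moreover, every real place of $k$ becomes complex in $E$.
\end{itemize}
Let $\omega=\prod_v\omega_v$ be the quadratic idele class character attached to $E$. Since $\prod_v\omega_v(-1)=1$, the number $r$ is even. For $0\leq j\leq r$, we fix an embedding $\sigma_j\colon E\to\C$ inducing $v_j$ on $k$.

Let $T$ be the norm-one torus of $E/k$, and let $T_c$ be the maximal compact subgroup of $T(\A_f)$. We put
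\[
U=T(k)\cap T_c=\{x\in\cO_E^\times\mid N_{E/k}(x)=1\},\qquad h=\#\bigl(T(k)\backslash T(\A_f)/T_c\bigr).
\]
For $j\geq1$, the map $\sigma_j$ is a unitary character of $U$. By the unit theorem, $U$ has rank one and $\sigma_0(U)$ is discrete and cocompact in $\C^\times$. The kernel of $|\sigma_0|$ on $U$ consists of the roots of unity in $U$. We equip $\C^\times$ with the Haar measure $d\rho\,d\vartheta/2\pi\rho$ in polar coordinates $(\rho,\vartheta)$.

\subsection{Algebras and groups}\label{groups}

Let $R$ be a non-empty finite set of finite places that are inert in $E$, with $\#R$ even. Let $D$ be the quaternion algebra over $k$ that is ramified exactly at $R\cup\{v_1,\ldots,v_r\}$. Then $E$ embeds in $D$. Let $\fn$ be a product of $s\geq0$ distinct primes of $k$ that split in $E$, and let $\cO\subset D$ be an Eichler order of level $\fn$.

We put $G=\SL_1(D)$ and $H=G(k_{v_0})\cong\SL_2(\C)$. The group $\cO^1$ of elements of reduced norm one is a cocompact lattice in $H$. By strong approximation, $G(k)$ is dense in $G(\A_f)$. We refer to \cite{MR03} for these facts.

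\subsection{Representations of $\SL_2(\C)$}

The unitary characters of $\C^\times$ are
\[
\theta_{m,t}(z)=(z/|z|)^m|z|^{\sqrt{-1}\,t}\qquad(m\in\Z,\ t\in\R).
\]
For such a character $\theta$, we denote by $\pi_\theta$ the representation of $H$ unitarily induced from the character $\operatorname{diag}(z,z^{-1})\mapsto\theta(z)$. We also write $\pi_{m,t}$. It is irreducible, and $\pi_\theta\cong\pi_{\theta'}$ if and only if $\theta'=\theta^{\pm1}$. For an integer $j\geq0$, the $\SU(2)$-type of dimension $2j+1$ occurs in $\pi_{m,t}$ if and only if $m$ is even and $|m|\leq2j$ (see \cite[Chapter II]{Kna86}).

For a cocompact lattice $\Gamma\subset H$, we denote by $m_\Gamma(\pi)$ the multiplicity of an irreducible unitary representation $\pi$ in $L^2(\Gamma\backslash H)$. The formulas of Kuga and Matsushima give the following (see \cite[Chapters II, VI, VII]{BW00}).

\begin{fact}\label{matsushima}
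Assume that $-1\in\Gamma$ and that $\Gamma/\{\pm1\}$ is torsion-free. Put $M=\Gamma\backslash\mathbb{H}^3$.
\begin{enumerate}
\item The spectrum of $M$ on $p$-forms is determined by the numbers $m_\Gamma(\pi)$, where $\pi$ runs over the representations having an $\SU(2)$-type of dimension $1$ if $p=0,3$, and of dimension $3$ if $p=1,2$.
\item We have $b_1(M)=m_\Gamma(\pi_{2,0})$.
\item The spectrum of the connection Laplacian on trace-free symmetric $2$-tensors has one eigenvalue for each copy of a representation $\pi$ having an $\SU(2)$-type of dimension $5$. This eigenvalue depends only on $\pi$, and it is $3+t^2/4$ for $\pi=\pi_{4,t}$.
\end{enumerate}
\end{fact}

\subsection{The trace formula}

For $\delta\in\C^\times\setminus\{\pm1\}$, we put
\[
N_\Gamma(\delta)=\sum_{\gamma}\vol(\Gamma_\gamma\backslash H_\gamma),
\]
where $\gamma$ runs over the conjugacy classes of $\Gamma$ with eigenvalues $\delta^{\pm1}$, and the centralizer $H_\gamma$ is identified with $\C^\times$. For $f\in C_c^\infty(H)$, let $f^A\in C_c^\infty(\C^\times)$ be its Harish-Chandra transform. The orbital integral of $f$ at $\operatorname{diag}(\delta,\delta^{-1})$ is $|\delta-\delta^{-1}|^{-2}f^A(\delta)$, and we have $\tr\pi_\theta(f)=\int_{\C^\times}f^A\theta$.

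\begin{fact}[Selberg]\label{selberg}
If $-1\in\Gamma$, then
\[
\sum_\pi m_\Gamma(\pi)\tr\pi(f)=\vol(\Gamma\backslash H)\bigl(f(1)+f(-1)\bigr)+\frac12\sum_{\delta\neq\pm1}\frac{N_\Gamma(\delta)}{|\delta-\delta^{-1}|^2}f^A(\delta).
\]
\end{fact}

Assume moreover that $\Gamma/\{\pm1\}$ is torsion-free. Each oriented closed geodesic $g$ of $M$ gives two conjugacy classes $\pm\gamma$. For both of them $\vol(\Gamma_\gamma\backslash H_\gamma)=\ell_0(g)/4$, where $\ell_0(g)$ is the length of the underlying primitive geodesic. Hence, for $\ell>0$ we have
\begin{equation}\label{lengths}
\sum_{|\delta|=e^{\ell/2}}N_\Gamma(\delta)=\frac12\sum_{g\text{ of length }\ell}\ell_0(g).
\end{equation}
The right-hand side is determined by the numbers of closed geodesics of each length, since these determine the numbers of primitive ones by induction on the length.

\section{Linked orientations}\label{links}

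In this section, we define the link and the lattices attached to it.

\subsection{Orientations}

Let $w\in R$. We denote by $\mathbb{F}_w$ the residue field of $E$ at $w$, and by $C_w\subset\mathbb{F}_w^\times$ the group of elements of norm one over $\cO_k/w$. It is cyclic of order $q_w+1$. Reduction gives a homomorphism $U\to C_w$, through which we regard characters of $C_w$ as characters of $U$.

The residue field $\overline{\cO}_w$ of the maximal order $\cO_w\subset D_w$ is also a quadratic extension of $\cO_k/w$. An \emph{orientation} at $w$ is an isomorphism $o_w\colon\overline{\cO}_w\to\mathbb{F}_w$ over $\cO_k/w$. This notion is classical (cf.\ \cite{Rib89}). It induces a surjection
\[
\rho_w\colon G(k_w)=\cO_w^1\longrightarrow C_w
\]
whose kernel is a pro-$p$ group, where $p$ is the residue characteristic. There are two orientations at $w$, and passing to the other one replaces $\rho_w$ by $\rho_w^{-1}$. Conjugation by $g\in D_w^\times$ preserves the two orientations if $\omega_w(\Nrd g)=1$, and exchanges them otherwise.

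\begin{rem}
Let $\chi_w$ be a character of $C_w$ with $\chi_w^2\neq1$. Then the two characters $\chi_w^{\pm1}\circ\rho_w$ form an $L$-packet of $G(k_w)$, of the kind denoted by $\{\tau_+,\tau_-\}$ in \cite[\S9]{Kak24}. An orientation amounts to a labelling of this packet.
\end{rem}

\subsection{The link}

\begin{df}
Two families of orientations $o=(o_w)_{w\in R}$ and $o'$ are \emph{linked} if they differ at an even number of places.
\end{df}

We attach a sign to each link class. Take an embedding $\iota\colon E\to D$. For a finite place $v$ that is inert in $E$, we define $\varepsilon_v\in\{\pm1\}$ as follows.
\begin{itemize}
\item If $v\in R$, we put $\varepsilon_v=1$ if and only if $o_v\circ\iota$ induces the identity of $\mathbb{F}_v$.
\item If $v\notin R$, then $\cO_v$ is a maximal order of $D_v\cong\mathrm{M}_2(k_v)$, that is, a vertex $y_v$ of the Bruhat--Tits tree. Let $y_v^\iota$ be the unique maximal order containing $\iota(\cO_{E,v})$. We put $\varepsilon_v=(-1)^{d(y_v,y_v^\iota)}$, where $d$ is the distance in the tree.
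\end{itemize}
Almost all $\varepsilon_v$ are equal to $1$, and we put $\varepsilon(o)=\prod_v\varepsilon_v$.

\begin{prop}\label{welldef}
The sign $\varepsilon(o)$ does not depend on $\iota$. Two families $o$ and $o'$ are linked if and only if $\varepsilon(o)=\varepsilon(o')$.
\end{prop}

\begin{proof}
Any other embedding has the form $(\Ad g)\circ\iota$ with $g\in D^\times$. This change multiplies $\varepsilon_v$ by $(-1)^{v(\Nrd g)}=\omega_v(\Nrd g)$. The product of these signs is $1$ by the reciprocity law, because $\Nrd g$ is positive at the real places. The second assertion holds because changing $o_w$ reverses $\varepsilon_w$ and no other factor.
\end{proof}

\subsection{The lattices}\label{lattices}

Let $X$ be a group of characters $\chi=(\chi_w)_{w\in R}$ of $\prod_{w\in R}C_w$ such that $\prod_w\chi_w(-1)=1$ for all $\chi\in X$. We define
\[
\Gamma_o=\Bigl\{\gamma\in\cO^1\ \Big|\ \prod_{w\in R}\chi_w(\rho_w(\gamma))=1\text{ for all }\chi\in X\Bigr\}.
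\]
This group contains $-1$. By strong approximation, it is a normal subgroup of index $\#X$ in $\cO^1$. We choose families $o_\pm$ with $\varepsilon(o_\pm)=\pm1$, and we put
\[
\Gamma_\pm=\Gamma_{o_\pm},\qquad M_\pm=\Gamma_\pm\backslash\mathbb{H}^3.
\]

\begin{lem}\label{torsion}
Assume that $[k:\Q]\in\{2,4\}$ and $\sqrt5\notin k$. If $\Gamma_o$ has no element of order $3$ or $4$, then $\Gamma_o/\{\pm1\}$ is torsion-free.
\end{lem}

\begin{proof}
An element of finite order other than $\pm1$ has a power whose order is $4$ or an odd prime $l$. In the latter case its trace generates $\Q(\cos(2\pi/l))$, which must lie in $k$. This forces $l=3$.
\end{proof}

\section{The comparison of the spectra}\label{comparison}

\subsection{The formula}

We define a function on $U$ by
\begin{equation}\label{Phi}
\Phi(x)=\prod_{j=1}^r\bigl(\sigma_j(x)-\sigma_j(x)^{-1}\bigr)\cdot\sum_{\chi\in X}\prod_{w\in R}\bigl(\chi_w(x)-\chi_w(x)^{-1}\bigr).
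\end{equation}
We have $\Phi(\pm1)=0$. Since $r+\#R$ is even, we also have $\Phi(x^{-1})=\Phi(x)$. Expanding the products, we write $\Phi=\sum_\psi c(\psi)\psi$ as a finite sum of distinct unitary characters $\psi$ of $U$, with $c(\psi)\in\Z$. For a unitary character $\theta$ of $\C^\times$, we put $c(\theta)=c(\theta\circ\sigma_0|_U)$. Then $c(\theta^{-1})=c(\theta)$.

\begin{thm}\label{formula}
There is a sign $e\in\{\pm1\}$ with the following properties.
\begin{enumerate}
\item If $\delta=\sigma_0(x)$ with $x\in U\setminus\{\pm1\}$, then
\[
N_{\Gamma_+}(\delta)-N_{\Gamma_-}(\delta)=e\,2^sh\cdot\vol(\sigma_0(U)\backslash\C^\times)\cdot|\delta-\delta^{-1}|^2\,\Phi(x).
\]
If $\delta\notin\sigma_0(U)$, then $N_{\Gamma_+}(\delta)=N_{\Gamma_-}(\delta)$.
\item For a unitary character $\theta\neq1$ of $\C^\times$, we have
\[
m_{\Gamma_+}(\pi_\theta)-m_{\Gamma_-}(\pi_\theta)=e\,2^sh\cdot c(\theta).
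\]
For $\theta=1$, the same holds with $c(1)/2$ in place of $c(\theta)$. All other irreducible unitary representations have the same multiplicity for $\Gamma_+$ and $\Gamma_-$.
\end{enumerate}
\end{thm}

The proof of Theorem \ref{formula} will be finished in \S\ref{proof_formula}. The argument of \S\ref{stab} is the stabilization of \cite{LaL79}; the phenomenon behind it is also known as selectivity \cite{CF99}.

\subsection{Stabilization}\label{stab}

We normalize the Haar measures at the places $v\neq v_0$ as follows. On $G(k_v)$, the subgroup $\cO_v^1$ has volume $1$ if $v$ is finite, and the whole group has volume $1$ if $v$ is real. On a torus, the maximal compact subgroup has volume $1$. For $\chi\in X$, we define functions $F_v=F_{\chi,v}$ on $G(k_v)$ by
\[
F_v=\begin{cases}
1&(v\text{ real}),\\
\text{the characteristic function of }\cO_v^1&(v\text{ finite},\ v\notin R),\\
\chi_v\circ\rho_v&(v\in R).
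\end{cases}
\]
Then $\sum_\chi\bigotimes_{v\neq v_0}F_{\chi,v}$ is the characteristic function of a compact open subgroup $K_o\subset\prod'_{v\neq v_0}G(k_v)$, divided by its volume. We have $G(k)\cap K_o=\Gamma_o$, and $G(k)\backslash G(\A)/K_o=\Gamma_o\backslash H$ by strong approximation. Hence the adelic trace formula for $f\otimes\sum_\chi\bigotimes_vF_{\chi,v}$ is the trace formula for $\Gamma_o$. Collecting the elements of a given trace, we obtain
\begin{equation}\label{adelic}
N_{\Gamma_o}(\delta)=\sum_{\chi\in X}\sum_\gamma\vol\bigl(G_\gamma(k)\backslash G_\gamma(\A)\bigr)\prod_{v\neq v_0}O_\gamma(F_{\chi,v}).
\end{equation}
Here, $\gamma$ runs over the conjugacy classes of $G(k)$ with eigenvalues $\delta^{\pm1}$ at $v_0$, and $O_\gamma$ denotes the orbital integral.

Assume that such an element $\gamma$ exists, and fix it. Then $E'=k(\gamma)$ is a quadratic field extension of $k$. Let $\omega'$ be its quadratic character. For $\kappa\in\{1,\omega'\}$ and $v\neq v_0$, we put
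\[
O_\gamma^\kappa(F_v)=\sum_{g\in G(k_v)\backslash D_v^\times/E_v'^\times}\kappa_v(\Nrd g)\,O_{g\gamma g^{-1}}(F_v).
\]
For $u\in D_v^\times$, a change of variables gives
\begin{equation}\label{equivariance}
O_\gamma^\kappa(F_v\circ\Ad u)=\kappa_v(\Nrd u)\,O_\gamma^\kappa(F_v).
\end{equation}

\begin{lem}\label{two_terms}
We have
\[
N_{\Gamma_o}(\delta)=\frac12\vol\bigl(G_\gamma(k)\backslash G_\gamma(\A)\bigr)\sum_{\chi\in X}\Bigl(\prod_{v\neq v_0}O_\gamma^1(F_{\chi,v})+\prod_{v\neq v_0}O_\gamma^{\omega'}(F_{\chi,v})\Bigr).
\]
The first product does not depend on $o$. The second product vanishes unless $E'\cong E$.
\end{lem}

\begin{proof}
By the Skolem--Noether theorem, the classes in \eqref{adelic} are those of $g\gamma g^{-1}$ with $g\in D^\times$. The reduced norm identifies them with $\Nrd(D^\times)/N(E'^\times)$, and all of them have the same volume factor. Similarly, the local classes are indexed by $\Nrd(D_v^\times)/N(E_v'^\times)$. This group is $k_v^\times/N(E_v'^\times)$ if $v$ is finite, and is trivial if $v$ is Archimedean.

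The group $\Nrd(D^\times)$ consists of the elements of $k^\times$ that are positive at all real places. By class field theory, the sequence
\[
1\longrightarrow k^\times/N(E'^\times)\longrightarrow\bigoplus_vk_v^\times/N(E_v'^\times)\xrightarrow{\ \omega'\ }\{\pm1\}\longrightarrow1
\]
is exact. Hence the global classes correspond bijectively to the families $(g_v)$ of local classes, almost all trivial, with $\prod_v\omega'_v(\Nrd g_v)=1$. This gives the formula.

Changing $o_w$ replaces $F_w$ by $F_w\circ\Ad u$ for a uniformizer $u$ of $D_w$. Thus the first product is independent of $o$ by \eqref{equivariance}. If $E'\not\cong E$, then by (H) the character $\omega'_v$ is ramified at some finite place $v$. The function $F_v$ is invariant under conjugation by $\cO_v^\times$, and $\Nrd(\cO_v^\times)=\cO_{k_v}^\times$. Therefore, \eqref{equivariance} gives $O_\gamma^{\omega'}(F_v)=0$.
\end{proof}

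\subsection{Local computations}

Now, let $x\in U\setminus\{\pm1\}$ and $\gamma=\iota(x)$. For a finite place $v$, let $n_v$ be the valuation of $x-x^{-1}$ at a place of $E$ above $v$. It is a non-negative integer that depends only on $v$, and it is the exponent of the conductor of the order $\cO_{k_v}[x]$.

\begin{lem}\label{local}
We have
\[
O_\gamma^\omega(F_v)=\begin{cases}
1&(v\text{ real}),\\
q_v^{n_v}&(v\text{ split in }E,\ v\nmid\fn),\\
2q_v^{n_v}&(v\mid\fn),\\
\varepsilon_v(-q_v)^{n_v}&(v\text{ inert in }E,\ v\notin R),\\
\varepsilon_v(-q_v)^{n_v}\bigl(\chi_v(x)-\chi_v(x)^{-1}\bigr)&(v\in R).
\end{cases}
\]
\end{lem}

\begin{proof}
The real case is clear. For finite $v$, we write $q=q_v$ and $n=n_v$. If $v\notin R$, the group $G(k_v)$ acts transitively on the edges of the tree and on the vertices of each parity.

First, assume that $v$ splits in $E$. There is only one local class. The subtree fixed by $\gamma$ is the $n$-neighbourhood of the apartment of $\iota(T)$. The branch at each vertex of the apartment, including that vertex, has $1+(q-1)(1+q+\cdots+q^{n-1})=q^n$ vertices. The torus $T(k_v)$ is the product of its maximal compact subgroup and an infinite cyclic group, whose generator translates the apartment by $2$. Modulo this cyclic group, the fixed subtree has $q^n$ vertices of each parity and $2q^n$ edges. These numbers are the orbital integrals for $v\nmid\fn$ and $v\mid\fn$ respectively.

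Next, assume that $v$ is inert and $v\notin R$. The fixed subtree is the ball of radius $n$ about $y_v^\iota$. The orbital integrals of the two local classes count its vertices at even and at odd distance from $y_v$. Hence we have
\[
O_\gamma^\omega(F_v)=\varepsilon_v\Bigl(1+\sum_{j=1}^n(-1)^j(q+1)q^{j-1}\Bigr)=\varepsilon_v(-q)^n.
\]

Finally, assume that $v\in R$. The function $F_v$ is a character of the compact group $G(k_v)$. The two local classes are those of $\gamma$ and $u\gamma u^{-1}$, where $u$ is a uniformizer of $D_v$. Their orbital integrals are $\chi_v(x)^{\varepsilon_v}$ and $\chi_v(x)^{-\varepsilon_v}$. Hence $O_\gamma^\omega(F_v)=\varepsilon_v(\chi_v(x)-\chi_v(x)^{-1})$. If $n>0$, then $x$ and $x^{-1}$ have the same image in $C_v$, and this difference vanishes. Thus we may insert the factor $(-q)^n$.
\end{proof}

\begin{lem}\label{product}
There is a sign $e$, independent of $x$, such that
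\[
\prod_{v\text{ finite}}\bigl(\omega_v(\varpi_v)q_v\bigr)^{n_v}=e\,|\sigma_0(x-x^{-1})|^2\prod_{j=1}^r\sigma_j(x-x^{-1}).
\]
\end{lem}

\begin{proof}
The product formula for $(x-x^{-1})^2\in k^\times$ gives
\[
\prod_vq_v^{n_v}=|\sigma_0(x-x^{-1})|^2\prod_{j=1}^r|\sigma_j(x-x^{-1})|.
\]
Fix $\eta\in E^\times$ of trace zero, and put $y=(x-x^{-1})/\eta\in k^\times$. Then $n_v=v(y)+v(\eta)$. By the reciprocity law for $y$, we have
\[
\prod_v\omega_v(\varpi_v)^{n_v}=e_1\prod_{j=1}^r\sgn\sigma_j(y),\qquad\text{where }e_1=\prod_v\omega_v(\varpi_v)^{v(\eta)}.
\]
Moreover, we have
\[
\sgn\sigma_j(y)\cdot|\sigma_j(x-x^{-1})|=\sigma_j(x-x^{-1})\cdot|\sigma_j(\eta)|/\sigma_j(\eta).
\]
Hence the formula holds with $e=e_1\prod_{j=1}^r|\sigma_j(\eta)|/\sigma_j(\eta)$. This is a sign, since each $\sigma_j(\eta)$ is purely imaginary and $r$ is even.
\end{proof}

\subsection{The proof of Theorem \ref{formula}}\label{proof_formula}

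Both $N_{\Gamma_\pm}(\delta)$ vanish unless $\delta$ is an algebraic integer and is an eigenvalue of an element of $G(k)$. By Lemma \ref{two_terms}, they can therefore differ only if $\delta=\sigma_0(x)$ with $x\in U$. In this case, we take $\gamma=\iota(x)$. Our choice of measures gives
\[
\vol\bigl(G_\gamma(k)\backslash G_\gamma(\A)\bigr)=h\cdot\vol(\sigma_0(U)\backslash\C^\times).
\]
By Lemmas \ref{local} and \ref{product}, we have
\[
\sum_{\chi\in X}\prod_{v\neq v_0}O_\gamma^\omega(F_{\chi,v})=\varepsilon(o)\,e\,2^s\,|\delta-\delta^{-1}|^2\,\Phi(x).
\]
Subtracting the formulas of Lemma \ref{two_terms} for $o_+$ and $o_-$, we obtain (1).

Then, we prove (2). The two lattices have the same covolume. Hence Fact \ref{selberg} and (1) give
\[
\sum_\pi\bigl(m_{\Gamma_+}(\pi)-m_{\Gamma_-}(\pi)\bigr)\tr\pi(f)=\frac{e\,2^sh}{2}\,\vol(\sigma_0(U)\backslash\C^\times)\sum_{x\in U}\Phi(x)f^A(\sigma_0(x)).
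\]
For a unitary character $\psi$ of $U$, the Poisson summation formula reads
\[
\vol(\sigma_0(U)\backslash\C^\times)\sum_{x\in U}\psi(x)f^A(\sigma_0(x))=\sum_{\theta\circ\sigma_0|_U=\psi}\tr\pi_\theta(f).
\]
Thus the difference of the traces equals $\frac12e\,2^sh\sum_\theta c(\theta)\tr\pi_\theta(f)$. All sums converge absolutely, so we may use the linear independence of the characters of irreducible unitary representations \cite[Lemma 6.1]{LaL79}. For $\theta\neq1$, the representation $\pi_\theta$ arises from the two distinct characters $\theta^{\pm1}$. This proves (2), and completes the proof of Theorem \ref{formula}. \qed

\begin{rem}
If $X$ is a product of groups of characters of the individual $C_w$, then $\Gamma_+=\Gamma_-$ and $\Phi=0$. Thus it is essential that the congruence condition ties different places together.
\end{rem}

\section{The case $k=\Q(\sqrt{-15})$}\label{caseA}

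In this section, we prove Theorem \ref{mainA}.

\subsection{Settings}

Put $k=\Q(\sqrt{-15})$ and $E=\Q(\sqrt{-3},\sqrt5)$. Let $\zeta\in E$ be a primitive cube root of unity, and put $\phi=(1+\sqrt5)/2$. We choose $\sigma_0$ so that $\sigma_0(\phi)>1$. By Lemma \ref{fieldA}, the condition (H) holds, and we have
\[
h=1,\qquad U=\langle-1\rangle\times\langle\zeta\rangle\times\langle\phi^2\rangle.
\]

Let $p$ be a prime such that
\begin{equation}\label{prime}
p\equiv17\pmod{180},\qquad u^3-3u-3\text{ has no root modulo }p.
\end{equation}
The prime $17$ satisfies \eqref{prime}, since the values of $u^3-3u$ modulo $17$ are $0,\pm1,\pm2,\pm5,\pm6,\pm8$. The condition depends only on the Frobenius class of $p$ in a fixed Galois extension of $\Q$ that is unramified at $17$. Hence infinitely many primes satisfy it, by the Chebotarev density theorem.

The primes $2$ and $p$ split in $k$. We choose places $w_1\mid2$ and $w_2\mid p$, and put $R=\{w_1,w_2\}$. Both are inert in $E=k(\zeta)$, since $2\equiv p\equiv2\pmod3$. The group $C_{w_1}$ has order $3$, and the order $p+1$ of $C_{w_2}$ is divisible by $9$. Let $\lambda_j$ be a character of $C_{w_j}$ of order $3$. Then $\lambda_1$ is faithful, whereas $\lambda_2$ is trivial on the elements of order $3$. Let $X$ be the group of order $3$ generated by $(\lambda_1,\lambda_2)$, and let $\fn$ be any product of $s$ distinct primes split in $E$. Then \eqref{Phi} becomes
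\begin{equation}\label{PhiA}
\Phi=2(\lambda_1-\lambda_1^{-1})(\lambda_2-\lambda_2^{-1}).
\end{equation}

\begin{lem}\label{manifoldA}
The spaces $M_\pm$ are closed orientable hyperbolic $3$-manifolds.
\end{lem}

\begin{proof}
We use Lemma \ref{torsion}. An element of order $4$ would give an embedding $k(\sqrt{-1})\to D$. This is impossible, because $w_2$ splits in $k(\sqrt{-1})$. Let $\gamma\in\cO^1$ have order $3$. Then $\rho_{w_1}(\gamma)$ and $\rho_{w_2}(\gamma)$ have order $3$ for any choice of the orientations. Hence $\lambda_1(\rho_{w_1}(\gamma))\lambda_2(\rho_{w_2}(\gamma))\neq1$, and $\gamma\notin\Gamma_\pm$.
\end{proof}

\begin{lem}\label{valuesA}
We have $\lambda_1(\zeta)\neq1$, $\lambda_2(\zeta)=1$, $\lambda_1(\phi^2)\neq1$, and $\lambda_2(\phi^2)\neq1$.
\end{lem}

\begin{proof}
The first two assertions hold because $\zeta$ has order $3$ in both $C_{w_1}$ and $C_{w_2}$. The trace of $\phi^2$ over $k$ is $3$. It is odd, so $\phi^2\neq1$ in $C_{w_1}$. If $\phi^2=y^3$ with $y\in C_{w_2}$, then $u=y+y^{-1}$ lies in $\Z/p\Z$ and satisfies $u^3-3u=3$. This contradicts \eqref{prime}.
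\end{proof}

\subsection{The proof of Theorem \ref{mainA}}

By \eqref{PhiA}, we have
\[
\Phi=2\sum_{a,b\in\{\pm1\}}ab\,\lambda_1^a\lambda_2^b.
\]

First, we prove (1). Each character $\lambda_1^a\lambda_2^b$ is non-trivial on $\zeta$, whereas $\theta_{0,t}(\sigma_0(\zeta))=1$. Hence $c(\theta_{0,t})=0$ for all $t$. By Theorem \ref{formula} (2), every representation with an $\SU(2)$-fixed vector has the same multiplicity for $\Gamma_+$ and $\Gamma_-$. Thus $M_+$ and $M_-$ are isospectral by Fact \ref{matsushima} (1).

Next, we prove (2). The character $\theta_{2,0}\circ\sigma_0$ of $U$ is trivial on $-1$ and on $\phi^2$, and it sends $\zeta$ to a primitive cube root of unity. By Lemma \ref{valuesA}, there is exactly one $a$ for which $\lambda_1(\zeta)^a$ is this root of unity. For this $a$, there is exactly one $b$ with $\lambda_1(\phi^2)^a\lambda_2(\phi^2)^b=1$. Hence $c(\theta_{2,0})=\pm2$. By Theorem \ref{formula} (2) and Fact \ref{matsushima} (2), we have
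\[
|b_1(M_+)-b_1(M_-)|=2^{s+1}.
\]

Then, we prove (3). The elements $x\in U$ with $|\sigma_0(x)|=\sigma_0(\phi^2)$ are $\pm x_j$, where $x_j=\zeta^j\phi^2$ and $j=0,1,2$. By Lemma \ref{valuesA}, we have
\[
\Phi(-x_j)=\Phi(x_j),\qquad\Phi(x_0)\neq0,\qquad\Phi(x_0)+\Phi(x_1)+\Phi(x_2)=0.
\]
Moreover, $|\sigma_0(x_j-x_j^{-1})|^2=7-2\cos(4\pi j/3)$ takes the values $5,8,8$. Therefore, we have
\[
\sum_{j=0}^2|\sigma_0(x_j-x_j^{-1})|^2\,\Phi(x_j)=-3\Phi(x_0)\neq0.
\]
By Theorem \ref{formula} (1), the sums \eqref{lengths} for $\Gamma_+$ and $\Gamma_-$ differ at $\ell=4\log\sigma_0(\phi)$. Hence the numbers of closed geodesics of $M_+$ and $M_-$ cannot agree for every length.

Finally, the pair $(k,D)$ is an invariant of the commensurability class, up to complex conjugation \cite[\S8.4]{MR03}. Thus different primes $p$ give different classes. This completes the proof of Theorem \ref{mainA}. \qed

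\section{The case $k=\Q(\sqrt[4]{3})$}\label{caseB}

In this section, we prove Theorem \ref{mainB}. We have to avoid $m=\pm2$ as well as $m=0$, and for this purpose we use twelfth roots of unity.

\subsection{Settings}

Put $k=\Q(\alpha)$ with $\alpha^4=3$, and $E=k(i)$ with $i^2=-1$. Then $r=2$. By Lemma \ref{fieldB}, the condition (H) holds, and the roots of unity in $E$ are the powers of $\zeta=(\alpha^2+i)/2$, which lies in $U$ and has order $12$. We define the embeddings by $\sigma_j(i)=\sqrt{-1}$ and
\[
\sigma_0(\alpha)=\sqrt[4]{3}\,\sqrt{-1},\qquad\sigma_1(\alpha)=\sqrt[4]{3},\qquad\sigma_2(\alpha)=-\sqrt[4]{3}.
\]
With $z=\exp(\pi\sqrt{-1}/6)$, we have $\sigma_0(\zeta)=z^5$ and $\sigma_1(\zeta)=\sigma_2(\zeta)=z$.

Let $R$ consist of the six primes of degree one
\[
w_1=(23,\alpha-4),\quad w_2=(47,\alpha-24),\quad w_3,w_4=(71,\alpha\mp16),\quad w_5,w_6=(179,\alpha\mp52).
\]
They are inert in $E$, since their norms are congruent to $3$ modulo $4$. The groups $C_j=C_{w_j}$ have the orders $24,48,72,72,180,180$. We choose characters $\lambda_j$ of $C_j$, of order $4$ for $j=1,2$ and of order $3$ for $j\geq3$. We also choose a character $\xi$ of $C_1$ of order $3$. From the orders of the groups, we read off the following.
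\begin{itemize}
\item For $j\geq2$, the character $\lambda_j$ is trivial on the elements of order dividing $12$.
\item The character $\lambda_1$ takes the value $-1$ on the elements of order $4$ or $12$, and $\lambda_1(-1)=1$.
\item The character $\xi$ is non-trivial on the elements of order $3$.
\end{itemize}
Let $X$ be the group of the characters
\[
\chi(a,b,d)=\bigl(\lambda_1^d\xi^b,\ \lambda_2^d,\ \lambda_3^a,\ \lambda_4^a,\ \lambda_5^{a+b},\ \lambda_6^{a-b}\bigr)\qquad(a,b\in\Z/3\Z,\ d\in\Z/4\Z).
\]
All of them are trivial on $-1$. The role of $b$ is to remove the elements of order $3$ without contributing to $\Phi$.

\begin{lem}\label{manifoldB}
The spaces $M_\pm$ are closed orientable hyperbolic $3$-manifolds.
\end{lem}

\begin{proof}
We have $\sqrt5\notin k$, since $5$ is unramified in $k$. An element of $\cO^1$ of order $3$ or $4$ has the same order in each $C_j$, for any choice of the orientations. The character $\chi(0,1,0)$ is non-trivial on it in the first case, and $\chi(0,0,1)$ is non-trivial on it in the second. Hence Lemma \ref{torsion} applies.
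\end{proof}

\begin{lem}\label{PhiB}
Put $P=\prod_{j=1}^6(\lambda_j-\lambda_j^{-1})$. Then we have
\[
\Phi=4(\sigma_1-\sigma_1^{-1})(\sigma_2-\sigma_2^{-1})P.
\]
Every character of $U$ that occurs in $P$ takes the value $-1$ on $\zeta$.
\end{lem}

\begin{proof}
A character $\chi(a,b,d)$ contributes to \eqref{Phi} only if none of its components has trivial square. This requires that $d$ be odd and that $a$, $a+b$, $a-b$ be non-zero. The last three conditions force $b=0$. The four remaining characters $\chi(\pm1,0,\pm1)$ all contribute $P$, since changing the sign of $a$ or of $d$ inverts an even number of components. The last assertion follows from $\lambda_1(\zeta)=-1$ and $\lambda_j(\zeta)=1$ for $j\geq2$.
\end{proof}

We will also use the element
\[
x_*=\frac{1+i\alpha}{1-i\alpha}.
\]
By Lemma \ref{fieldB}, it lies in $U$, it is not a square in $C_1$ or $C_2$, and it is not a cube in $C_j$ for $j\geq3$. Hence $\lambda_j(x_*)^2\neq1$ for all $j$, and we have $P(x_*)\neq0$. Moreover, $\sigma_0(x_*)$ is real and $\sigma_1(x_*)\sigma_2(x_*)=1$.

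\subsection{The proof of Theorem \ref{mainB}}

By Lemma \ref{PhiB}, every character occurring in $\Phi$ takes one of the values $z^4,z^6,z^8$ on $\zeta$. On the other hand, $\theta_{m,t}(\sigma_0(\zeta))=z^{5m}$. Hence
\begin{equation}\label{support}
c(\theta_{m,t})=0\quad\text{unless }m\equiv4,6,8\pmod{12}.
\end{equation}
In particular, $c(\theta_{m,t})=0$ for $m=0,\pm2$. By Theorem \ref{formula} (2) and Fact \ref{matsushima} (1), the manifolds $M_+$ and $M_-$ are $p$-isospectral for all $p$.

It remains to treat the symmetric $2$-tensors. Let $\Phi_m$ be the sum of the terms $c(\psi)\psi$ of $\Phi$ with $\psi(\zeta)=z^{5m}$. By Lemma \ref{PhiB}, we have
\[
\Phi_4=4\,\sigma_1\sigma_2P,\qquad\Phi_{-4}=4\,(\sigma_1\sigma_2)^{-1}P.
\]
Write $|\sigma_0(U)|=\exp(L\Z)$ with $L>0$. Since the kernel of $|\sigma_0|$ on $U$ is $\langle\zeta\rangle$, the map $t\mapsto\theta_{m,t}\circ\sigma_0$ is a bijection from $\R/(2\pi/L)\Z$ onto the set of unitary characters $\psi$ of $U$ with $\psi(\zeta)=z^{5m}$. Since $\sigma_0(x_*)$ is real, we obtain
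\[
\sum_{t\in\R/(2\pi/L)\Z}\bigl(c(\theta_{4,t})+c(\theta_{-4,t})\bigr)|\sigma_0(x_*)|^{\sqrt{-1}\,t}=\Phi_4(x_*)+\Phi_{-4}(x_*)=8P(x_*)\neq0.
\]
Hence there is a real number $t$ such that $c(\theta_{4,t})+c(\theta_{-4,t})\neq0$.

By \eqref{support} and Theorem \ref{formula} (2), among the representations with an $\SU(2)$-type of dimension $5$, only the $\pi_{4,t'}$ can have different multiplicities for $\Gamma_+$ and $\Gamma_-$. Those with the eigenvalue $3+t^2/4$ are $\pi_{4,t}$ and $\pi_{4,-t}\cong\pi_{-4,t}$, which coincide if $t=0$. In both cases, the difference of the multiplicities of this eigenvalue on $M_+$ and $M_-$ is a non-zero multiple of $c(\theta_{4,t})+c(\theta_{-4,t})$, by Fact \ref{matsushima} (3). Thus the two spectra differ.

Finally, the level $\fn$ is arbitrary and the volume tends to infinity with its norm. Hence we obtain infinitely many pairs. This completes the proof of Theorem \ref{mainB}. \qed

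\section{Appendix: Arithmetic of the two fields}\label{app}

In this appendix, we verify the facts used in \S\S\ref{caseA}--\ref{caseB}.

\begin{lem}\label{fieldA}
In the setting of \S\ref{caseA}, the condition {\rm(H)} holds, $h=1$, and $U=\langle-1\rangle\times\langle\zeta\rangle\times\langle\phi^2\rangle$.
\end{lem}

\begin{proof}
The field $k$ has class number $2$ and no real place, and $E$ is its genus field. This gives (H).

The discriminant of $E$ is $225$, so its Minkowski bound is less than $3$. There is no ideal of norm $2$, since $2$ is inert in $\Q(\sqrt5)$. Hence $\cO_E$ is a principal ideal domain. The group $T(\A_f)/T_c$ consists of the ideals $\mathfrak{a}/\overline{\mathfrak{a}}$, where the bar is the non-trivial automorphism of $E/k$. Each of them has a generator $y/\overline{y}\in T(k)$. Thus $h=1$.

Let $u\in\cO_E^\times$. Its norm to $\Q(\sqrt5)$ is a totally positive unit. Since the fundamental unit $\phi$ has norm $-1$, this norm equals $\phi^{2j}$ for some $j$. Then all conjugates of $u\phi^{-j}$ have absolute value $1$, so it is a root of unity. The roots of unity in $E$ are the powers of $-\zeta$. Hence $\cO_E^\times=\langle-\zeta\rangle\times\langle\phi\rangle$. Finally, $N_{E/k}(-\zeta)=1$ and $N_{E/k}(\phi)=-1$.
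\end{proof}

\begin{lem}\label{fieldB}
In the setting of \S\ref{caseB}, we have the following.
\begin{enumerate}
\item The condition {\rm(H)} holds, and the roots of unity in $E$ are the powers of $\zeta$.
\item The element $x_*$ lies in $U$. It is not a square in $C_1$ or $C_2$, and it is not a cube in $C_j$ for $j\geq3$.
\end{enumerate}
\end{lem}

\begin{proof}
The polynomials $Y^4-3$ and $(Y+1)^4-3$ are Eisenstein at $3$ and $2$ respectively. Hence $\cO_k=\Z[\alpha]$, the discriminant is $-6912$, and the Minkowski bound is less than $10$. The unique primes above $2$ and $3$ are $(1+\alpha)$ and $(\alpha)$. There is no prime of norm $5$ or $7$, since $3$ is not a square modulo $5$ or $7$. Thus $k$ has class number $1$. Since $r=2$ and $-1$ is a unit, its narrow class number is at most $2$. The extension $E=k(\sqrt{-1})=k(\sqrt{-3})$ is unramified at all finite places, and it has no real place. This gives (H). The group $\operatorname{Gal}(E/\Q)$ is dihedral of order $8$, so the largest abelian subfield of $E$ is $\Q(\zeta)$. This proves (1).

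The element $x_*$ has norm $1$ and trace $2(1-\alpha^2)/(1+\alpha^2)=2\alpha^2-4$ over $k$. Hence it lies in $U$. Put $V_n=x_*^n+x_*^{-n}$, so that $V_{2n}=V_n^2-2$ and $V_{3n}=V_n^3-3V_n$.

If $x_*$ is a square in $C_j$, then $V_1+2$ is a square in $\cO_k/w_j$. At $w_1$ and $w_2$, we have $\alpha^2\equiv16\pmod{23}$ and $\alpha^2\equiv12\pmod{47}$. Thus $V_1+2$ is $7$ modulo $23$ and $22$ modulo $47$, and neither is a square.

At the remaining places, we obtain the following values.
\[
\begin{array}{c|ccccc}
q&\alpha^2&V_1&V_2&V_4&V_{12}\\\hline
71&43&11&48&30&1\\
179&19&34&80&133&-1
\end{array}
\]
Hence $x_*^{12}$ has order $6$ or $3$ in $C_j$, so the order of $x_*$ is divisible by $9$. The $3$-part of $\#C_j$ is $9$ in both cases. Therefore $x_*$ is not a cube in $C_j$.
\end{proof}

\begin{thebibliography}{LMR16}

\bibitem[BP24]{BP24}
A.~Bartel and A.~Page, \emph{Vign\'eras orbifolds: isospectrality, regulators, and torsion homology}, preprint, 2024.

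\bibitem[BW00]{BW00}
A.~Borel and N.~Wallach, \emph{Continuous cohomology, discrete subgroups, and representations of reductive groups}, 2nd ed., Amer. Math. Soc., 2000.

\bibitem[CF99]{CF99}
T.~Chinburg and E.~Friedman, \emph{An embedding theorem for quaternion algebras}, J. London Math. Soc. (2) \textbf{60} (1999), 33--44.

\bibitem[DR11]{DR11}
P.~G.~Doyle and J.~P.~Rossetti, \emph{Laplace-isospectral hyperbolic $2$-orbifolds are representation-equivalent}, preprint, 2011.

\bibitem[Ike80]{Ike80}
A.~Ikeda, \emph{On lens spaces which are isospectral but not isometric}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{13} (1980), 303--315.

\bibitem[Kak24]{Kak24}
H.~Kakuhama, \emph{Local theta correspondences and Langlands parameters for rigid inner twists}, arXiv preprint, 2024.

\bibitem[Kal16]{Kal16}
T.~Kaletha, \emph{Rigid inner forms of real and $p$-adic groups}, Ann. of Math. (2) \textbf{184} (2016), 559--632.

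\bibitem[KM26]{KM26}
J.~Katz and D.~B.~McReynolds, \emph{Isospectral congruence manifolds, spectral rigidity, and a converse to Vign\'eras}, arXiv:2610.39874.

\bibitem[Kna86]{Kna86}
A.~W.~Knapp, \emph{Representation theory of semisimple groups}, Princeton Univ. Press, 1986.

\bibitem[LaL79]{LaL79}
J.-P.~Labesse and R.~P.~Langlands, \emph{$L$-indistinguishability for $\SL(2)$}, Canad. J. Math. \textbf{31} (1979), 726--785.

\bibitem[LL24]{LL24}
E.~A.~Lauret and B.~Linowitz, \emph{The spectral geometry of hyperbolic and spherical manifolds: analogies and open problems}, New York J. Math. \textbf{30} (2024), 682--721.

\bibitem[LMR16]{LMR16}
E.~A.~Lauret, R.~J.~Miatello, and J.~P.~Rossetti, \emph{Spectra of lens spaces from $1$-norm spectra of congruence lattices}, Int. Math. Res. Not. (2016), 1054--1089.

\bibitem[MR03]{MR03}
C.~Maclachlan and A.~W.~Reid, \emph{The arithmetic of hyperbolic $3$-manifolds}, Grad. Texts in Math. 219, Springer, 2003.

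\bibitem[MiR01]{MiR01}
R.~J.~Miatello and J.~P.~Rossetti, \emph{Flat manifolds isospectral on $p$-forms}, J. Geom. Anal. \textbf{11} (2001), 649--667.

\bibitem[PR07]{PR07}
G.~Prasad and A.~S.~Rapinchuk, \emph{Weakly commensurable arithmetic groups, lengths of closed geodesics and isospectral locally symmetric spaces}, arXiv:0705.2891.

\bibitem[Rib89]{Rib89}
K.~A.~Ribet, \emph{Bimodules and abelian surfaces}, Adv. Stud. Pure Math. \textbf{17} (1989), 359--407.

\bibitem[Sun85]{Sun85}
T.~Sunada, \emph{Riemannian coverings and isospectral manifolds}, Ann. of Math. (2) \textbf{121} (1985), 169--186.

\bibitem[Vig80]{Vig80}
M.-F.~Vign\'eras, \emph{Vari\'et\'es riemanniennes isospectrales et non isom\'etriques}, Ann. of Math. (2) \textbf{112} (1980), 21--32.

\end{thebibliography}

\end{document}
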